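\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{question}[defn]{Question}
\newtheorem*{thm*}{Theorem}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[defn]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\one}{\mathbf 1}
\newcommand{\kb}{\bar k}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\SH}{\mathcal{SH}}
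\newcommand{\SHs}{\mathcal{SH}^{S^1}}
\newcommand{\Sus}{\Sigma^\infty}
\newcommand{\Susp}{\Sigma^\infty_+}
\newcommand{\Bmot}{B_{\mathrm{mot}}}
\newcommand{\Lmot}{L_{\mathrm{mot}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\fib}{fib}

\title{Weak homotopy invariance over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a reductive group over an algebraic extension $K$ of $\F_p$.
We prove that the homology of $G(K)$ has Morel's weak homotopy invariance property in every degree:
the map $BG(K)\to B\Sing G(K)$ is an isomorphism on homology with $\Z[\frac1p]$-coefficients,
and on integral homology if $K$ is infinite.
This is an unstable form of the agreement of Quillen's and Karoubi--Villamayor's K-theory for these fields.
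The proof rests on a Galois descent theorem for effective motivic spaces over a finite field.
As an application, we express the sections over a finite field of all higher $\A^1$-homotopy sheaves
of simply connected groups, and of $\Pp^1$, through the homotopy theory of Lie groups.
\end{abstract}

\tableofcontents

\section{Introduction}

The K-theory space of a field $K$ can be obtained from $B\GL(K)$ in two ways.
One can apply the plus construction, or one can force polynomial paths of matrices to become homotopies.
The second procedure makes sense for any algebraic group $G$ over $K$.
Let $\Delta^\bullet_K$ be the cosimplicial scheme of algebraic simplices, and put $\Sing G(K)=G(\Delta^\bullet_K)$.
The inclusion of the constant simplices gives a map
\[
 c_K\colon BG(K)\longrightarrow B\Sing G(K).
\]
For the infinite general linear group this map is well understood.

\begin{thm*}[{\cite[\S IV.11]{Wei13}, \cite{Qui72}}]
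For every field $K$, the map $B\GL(K)\to B\Sing\GL(K)$ has acyclic fiber.
If $K=\F_q$, its target is the fiber of $\psi^q-1\colon BU\to BU$.
\end{thm*}

For groups of finite rank, the corresponding property is called \emph{weak homotopy invariance}.

\begin{question}\label{q:main}
Let $G$ be a reductive group over $K$. With which coefficients is $c_K$ an isomorphism on homology?
\end{question}

Morel isolated this property in his approach to the Friedlander--Milnor conjecture \cite{Mor11}.
Hutchinson and Wendt studied it over general fields, and found that for $\SL_2$ it fails in degree three
over many fields that are not algebraically closed \cite{HW15}.
For a non-commutative reductive group over a finite field, the positive results known to us
are confined to low degrees and to the range of homological stability.
We answer Question~\ref{q:main} in all degrees for finite fields and their algebraic extensions.

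\begin{introthm}[Theorem~\ref{thm:main}]\label{intro:main}
Let $K$ be an algebraic extension of $\F_p$ and $G$ a connected reductive group over $K$.
The fiber of $c_K$ is $\Z[\frac1p]$-acyclic, so that
\[
 H_*\bigl(G(K),\Z[\tfrac1p]\bigr)\xrightarrow{\ \cong\ }H_*\bigl(B\Sing G(K),\Z[\tfrac1p]\bigr).
\]
If $K$ is infinite, the fiber is acyclic, and $c_K$ is a plus construction.
\end{introthm}

\begin{rmk}
Over a finite field it is necessary to invert $p$.
If $G\neq1$ is simply connected, we will see that $B\Sing G(K)$ has the mod $p$ homology of a point.
The finite group $G(K)$ does not, because its order is divisible by $p$.
We make no claim about other fields, and we prove no new case of the Friedlander--Milnor conjecture;
see Remark~\ref{rmk:FM}.
\end{rmk}

Over $\overline{\F}_p$ and with $\Z/\ell$-coefficients, $\ell\ne p$, we follow Morel's strategy \cite{Mor11}
of comparing both sides of $c_K$ with the \'etale cohomology of $BG$.
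For the source this is a theorem of Friedlander--Mislin \cite{FM84},
and for the target we use the unstable rigidity theorem of Mattis \cite{Mat25}.
It remains to descend to finite fields, and to control the rational and $p$-primary parts.
We now describe the results that accomplish this.

\subsection*{Galois descent for motivic spaces over a finite field}

Let $k$ be a finite field and $\phi$ the Frobenius automorphism of $\kb$ over $k$.
Friedlander turned Lang's theorem into a statement about homotopy types:
after $\ell$-completion, $BG(k)$ is the anima of homotopy fixed points of $\phi$ on the completion of $BG(\kb)$ \cite{Fri82}.
A motivic space is only a Nisnevich sheaf, so in general it has no such property.
We show that effectivity (Definition~\ref{def:effective}) supplies it.

\begin{introthm}[Proposition~\ref{prop:at-p} and Theorem~\ref{thm:descent}]\label{intro:descent}
Let $k$ be a finite field of characteristic $p$, and $X$ a simply connected $2$-effective motivic space over $k$.
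\begin{enumerate}
\item For $K/k$ algebraic, the homotopy groups of $X(K)$ are $\Z[\frac1p]$-modules.
\item If these groups are torsion for all finite $K/k$, then $X(k)\to X(\kb)^{h\phi}$
is an isomorphism on $\pi_n$ for $n\ge2$.
\end{enumerate}
\end{introthm}

The theorem applies to the motivic localization $\Bmot G$ of $BG$, whose value on $K$ is $B\Sing G(K)$.

\begin{introthm}[Theorems~\ref{thm:effective} and~\ref{thm:torsion}]\label{intro:effective}
Let $G$ be a simply connected semisimple group, not necessarily split, over a finite field $k$.
Then $\Bmot G$ is simply connected and $2$-effective,
and $(\Bmot G)(K)$ has torsion homotopy groups for every algebraic $K/k$.
\end{introthm}

\subsection*{Motivic homotopy groups over a finite field}

The study of the groups $\pi_n^{\A^1}(G)(K)=\pi_n\Sing G(K)$ goes back to Jardine \cite{Jar83}.
Outside the stable range they have been computed one degree at a time,
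see e.g.\ \cite{Mor12,VW16} for $n=1$ and \cite{AF14} for $\pi_2^{\A^1}(\SL_2)$.
Over a finite field we can treat all $n$ at once.
Write $S^3\{m\}$ for the fiber of the self-map of $S^3$ of degree $m$.

\begin{introcor}[Corollaries~\ref{cor:groups} and~\ref{cor:sl2}]\label{intro:groups}
Let $G$ be simply connected and semisimple over $\F_q$.
The groups $\pi_n^{\A^1}(G)(\F_q)$ are finite of order prime to $p$.
If $G(\F_q)$ is perfect, then
\[
 \pi_n^{\A^1}(G)(\F_q)\cong\pi_{n+1}\bigl(BG(\F_q)^+\bigr)[\tfrac1p].
\]
For every $q$ we have $\Sing\SL_2(\F_q)\simeq S^3\{q^2-1\}$, and for $n\ge2$ there are exact sequences
\[
 0\to\pi_{n+1}(S^3)/(q^2-1)\to\pi_n^{\A^1}(\Pp^1)(\F_q)\to\pi_n(S^3)[q^2-1]\to0 .
\]
\end{introcor}

\subsection*{Linear outline}

Section~\ref{sec:prelim} states the results that we quote, along with some facts on reductive groups.

Section~\ref{sec:effective} derives the effectivity of $\Bmot G$ from the Bruhat cells of codimension at most one.

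Sections~\ref{sec:at-p} and~\ref{sec:rational} use the Frobenius endomorphism to dispose of the $p$-primary
and of the rational homotopy. This completes Theorem~\ref{intro:effective}.

Section~\ref{sec:descent} completes Theorem~\ref{intro:descent}, and Section~\ref{sec:main} proves Theorem~\ref{intro:main}.

Corollary~\ref{intro:groups} is the subject of Section~\ref{sec:application}.

\subsection*{Notation}

We work with $\infty$-categories, and call homotopy types \emph{anima}.
The base field $k$ is perfect of characteristic $p>0$, and $\ell$ is a prime different from $p$.
\begin{center}
\begin{tabular}{l|l}
$\Sm_k$ & smooth $k$-schemes of finite type\\
$\Lmot$ & motivic localization of presheaves on $\Sm_k$\\
$\SHs(k)$, $\SH(k)$ & motivic $S^1$-spectra and $\Pp^1$-spectra, with unit $\one$\\
$\omega^\infty$ & the forgetful functor $\SH(k)\to\SHs(k)$\\
$M_{-1}$ & contraction of a sheaf of groups $M$\\
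$Y^\wedge_\ell$ & Bousfield--Kan completion of an anima $Y$\\
$Y^{h\phi}$ & homotopy equalizer of a self-map $\phi$ and the identity\\
$A[m]$ & $m$-torsion of an abelian group $A$
\end{tabular}
\end{center}
For a presheaf $Y$ on $\Sm_k$ and an algebraic extension $K/k$, we let $Y(K)$ be the colimit of the values of $Y$
on the finite subextensions. For $E\in\SH(k)$ we put $E(K)=(\omega^\infty E)(K)$.
Evaluation at $K$ commutes with taking Nisnevich homotopy sheaves,
and on $\SHs(k)$ and $\SH(k)$ it preserves colimits.

\section{Preliminaries}\label{sec:prelim}

\subsection{Effective spectra}

We use the following results of Morel \cite{Mor12} freely.
Let $X$ be a pointed motivic space.
For $n\ge1$, the sheaf $\pi_nX$ is trivial as soon as it is trivial on all finitely generated fields over $k$.
For $n\ge2$ it is strictly $\A^1$-invariant, and the simply connected cover of $X$ is a motivic space.
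If $X$ is connected, then $\pi_n\Omega_{\Gm}X=(\pi_nX)_{-1}$; the same formula holds for $S^1$-spectra.
A Nisnevich sheaf of spectra with strictly $\A^1$-invariant homotopy sheaves is $\A^1$-invariant.
Finally, the endomorphism ring of $\Sus\Gm$ in $\SHs(k)$ is $\mathrm{GW}(k)$, and $t\mapsto t^m$ has rank $m$.

For $w\ge0$, an object of $\SHs(k)$ or $\SH(k)$ is \emph{$w$-effective} if it lies in the localizing subcategory
generated by the $\Susp Y\wedge\Gm^{\wedge w}$ with $Y\in\Sm_k$.
Effectivity is additive under smash products. We write $f_wE\to E$ for the $w$-effective cover of $E\in\SH(k)$.

\begin{lem}\label{lem:purity}
Let $Y\in\Sm_k$.
\begin{enumerate}
\item If $Z\subset Y$ is closed of codimension $\ge c$, then $\Susp(Y\setminus Z)\to\Susp Y$ has $c$-effective cofiber in $\SHs(k)$.
\item If $Y$ is a rational variety over a finite extension $L/k$, then $\Susp Y\to\Susp\Spec L$ has $1$-effective cofiber.
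\end{enumerate}
\end{lem}
\begin{proof}
If $Z$ is smooth with trivial normal bundle of rank $c$, the cofiber in (1) is $\Susp Z\wedge(\Pp^1)^{\wedge c}$
by homotopy purity \cite[\S3, Theorem 2.23]{MV99}.
Since $k$ is perfect, any $Z$ has a finite stratification by such subschemes.
For (2), apply (1) to a dense open subset common to $Y$ and an affine space over $L$.
\end{proof}

\begin{thm}[Levine]\label{thm:levine}\leavevmode
\begin{enumerate}
\item The functor $\omega^\infty$ preserves $w$-effective objects.
\item The cofiber of $f_1\one\to\one$ is the motivic cohomology spectrum $H\Z$.
\item Suppose that $k$ has finite cohomological dimension and $E\in\SH(k)$ is compact.
For every $n$, the tower of groups $\bigl(\pi_n((f_wE)(k)/\ell)\bigr)_w$ is pro-zero.
\end{enumerate}
\end{thm}
\begin{proof}
For (1) and (2) see \cite{Lev08}, and also \cite[\S6]{BY20}.
Statement (3) is the main theorem of \cite{Lev13} for $E/\ell$; see also \cite[\S5]{BEO22}.
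\end{proof}

\subsection{Effective spaces}

\begin{defn}\label{def:effective}
Let $S^{4,2}=S^2\wedge\Gm^{\wedge2}$.
We call a pointed simply connected motivic space \emph{$2$-effective} if it is weakly $S^{4,2}$-cellular in the sense of \cite{ABH23},
i.e.\ if its localization at the projections $S^{4,2}\times Y\to Y$, $Y\in\Sm_k$, is contractible.
\end{defn}

\begin{lem}\label{lem:criterion}
A pointed simply connected motivic space $X$ is $2$-effective if $\Sus X\in\SHs(k)$ is $2$-effective.
\end{lem}
\begin{proof}
Let $X\to X'$ be the localization. By its universal property, it is enough to show that this map is null.
It lifts to the simply connected cover $X''$ of $X'$.
We have $\Omega^2\Omega_{\Gm}^2X''\simeq\Omega^2\Omega_{\Gm}^2X'\simeq*$, so every homotopy sheaf $M$ of $X''$ satisfies $M_{-2}=0$.
A $2$-effective spectrum has no nonzero maps to any shift of such an $M$. Hence $\tilde H^*_{\mathrm{nis}}(X,M)=0$.
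The Postnikov tower of $X''$ now shows that the anima of pointed maps $X\to X''$ is contractible.
\end{proof}

The next two theorems are our main inputs from unstable motivic homotopy theory.
The first allows one to prove statements about effective spaces by induction from statements about spectra,
a method used in \cite{Mat25} for \'etale sheafification.

\begin{thm}[Asok--Bachmann--Hopkins]\label{thm:tower}
Let $X$ be simply connected and $2$-effective.
Then $X$ is the limit of a tower of pointed motivic spaces $(X_i)_i$ with $X_0=*$ and with fiber sequences
\[
 X_{i+1}\to X_i\to\Omega^\infty\omega^\infty E_i ,
\]
where the $E_i\in\SH(k)$ are $2$-effective and the connectivity of $\Omega^\infty\omega^\infty E_i$ tends to infinity.
\end{thm}
\begin{proof}
This is \cite[Construction 4.1.7 and Remark 4.1.13]{ABH23}, in the form given in \cite[\S2.3]{Mat25}.
\end{proof}

In particular, the connectivity of $X(K)\to X_i(K)$ tends to infinity with $i$, uniformly in the algebraic extension $K/k$.

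For a presheaf of anima $Y$ on $\Sm_k$, let $H^n_\et(Y,\Z/\ell)$ be the group of homotopy classes of maps
from $Y$ to the \'etale Eilenberg--MacLane sheaf $K_\et(\Z/\ell,n)$.
The latter is a motivic space, so $Y$ and $\Lmot Y$ have the same \'etale cohomology.
If $k$ is algebraically closed, evaluation at $k$ gives a natural map
\[
 \varepsilon_Y\colon H^*_\et(Y,\Z/\ell)\to H^*(Y(k),\Z/\ell).
\]

\begin{thm}[Mattis]\label{thm:rigidity}
If $k$ is algebraically closed and $X$ is simply connected and $2$-effective, then $\varepsilon_X$ is an isomorphism.
\end{thm}
\begin{proof}
The localization $X\to X[\frac1p]$ inverts $p$ in all homotopy sheaves \cite[\S4.3]{AFH22}.
It is thus a mod $\ell$ homology equivalence on stalks, and changes neither side of $\varepsilon$.
It preserves $2$-effectivity by \cite[Proposition 4.3.4]{ABH23}. So we may assume that $X$ is $\Z[\frac1p]$-local.
Then \cite[Proposition 8.4 and Theorem 6.6]{Mat25} say that the map from the constant sheaf on $X(k)$
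to the \'etale hypersheafification of $X$ is an $\ell$-equivalence.
On cohomology this map induces $\varepsilon_X$.
\end{proof}

\subsection{Simply connected groups}\label{sec:groups}

Here $k=\F_q$, and $G$ is a simply connected semisimple group over $k$.
By Lang's theorem $G$ is quasi-split.
Choose opposite Borel subgroups $B=TU$ and $B^-=TU^-$ defined over $k$.
The fundamental weights $\omega_1,\dots,\omega_r$ form a basis of the characters of $T_{\kb}$ which is permuted by $\phi$.
They therefore identify $T$ with $\Res_{A/k}\Gm$ for a finite \'etale $k$-algebra $A$.
We regard $T$ as an open subset of the affine space $V=\Res_{A/k}\A^1$.

The group $G_{\kb}$ is the union of the Bruhat cells $U^-wB$, and the codimension of $U^-wB$ is the length of $w$.
Galois orbits of cells stratify $G$.
Let $G_0=U^-B$ be the big cell, and let $G_1$ be the union of the strata of codimension at most one.
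Let $V_1\subset V$ be the open subset where, over $\kb$, at most one coordinate vanishes.

\begin{lem}\label{lem:bruhat}\leavevmode
\begin{enumerate}
\item If $L$ is the field of definition of $w$, the corresponding stratum of $G$ is isomorphic to $\A^a_L\times_LT_L$ for some $a$,
and its normal bundle is trivial.
\item The projection $G_0\to T$ extends to a morphism $\theta\colon G_1\to V_1$.
The scheme-theoretic preimage of the smooth divisor $V_1\setminus T$ is the smooth divisor $G_1\setminus G_0$,
and $\theta$ induces a bijection between their geometric components.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By Lang's theorem $w$ has a representative $n\in G(L)$. Put $U'=nU^-n^{-1}$. Multiplication gives an isomorphism
\[
 (U'\cap U)\times(U'\cap U^-)\times nB\xrightarrow{\ \cong\ }nU^-B
\]
onto an open subset of $G_L$, and the cell of $w$ is the locus where the first factor is $1$.
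The unipotent groups occurring here are affine spaces.
The \'etale map $G_L\to G$ takes this cell isomorphically onto the stratum, which proves the claim.

(2) Over $\kb$, the function $u^-tu\mapsto\omega_i(t)$ extends to a matrix coefficient $\theta_i$ of the $i$-th fundamental representation.
It is semi-invariant under $B^-\times B$, and it vanishes on $U^-wB$ exactly if $w\omega_i\ne\omega_i$.
For a simple reflection $w=s_j$ this means $i=j$.
On the copy of $\SL_2$ belonging to the $i$-th simple root, $\theta_i$ is the upper left matrix entry.
Hence $\theta_i$ vanishes to first order along $U^-s_iB$.
The Galois group permutes the $\theta_i$ as it permutes the $\omega_i$, so $\theta=(\theta_i)_i$ descends to $k$.
\end{proof}

Write $\Bmot G=\Lmot BG$.

\begin{prop}\label{prop:sections}
For every algebraic $K/k$ there is a natural equivalence $(\Bmot G)(K)\simeq B\Sing G(K)$,
under which $BG\to\Bmot G$ induces $c_K$.
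Moreover $\Omega\Bmot G\simeq\Lmot G$, and $\Bmot G$ is simply connected.
The same holds with $\kb$ as base field.
\end{prop}
\begin{proof}
The group $G$ is isotropic.
By the theorems of Asok--Hoyois--Wendt \cite{AHW18,AHW20}, the second of which covers finite fields,
Nisnevich $G$-torsors are $\A^1$-invariant on smooth affine schemes,
and on such schemes $\Lmot G$ and $\Bmot G$ are computed by applying $\Sing$ to $G$ and to $B_{\mathrm{nis}}G$.
In particular all Nisnevich torsors on $\Delta_K^n$ are trivial. This gives the first two claims.
For every field $F/k$ it also gives $\pi_1(\Bmot G)(F)=\pi_0\Sing G(F)$.
This group is trivial, because $G(F)$ is generated by $U(F)$ and $U^-(F)$
when $G$ is quasi-split and simply connected (Steinberg, see \cite{Gil09}).
\end{proof}

\subsection{Finite groups of Lie type}

We keep the notation of Section~\ref{sec:groups}. Let $G_\CC$ be the complex Lie group with the root datum of $G_{\kb}$.

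\begin{thm}[Friedlander, Friedlander--Mislin]\label{thm:friedlander}\leavevmode
\begin{enumerate}
\item The map $\varepsilon\colon H^*_\et(BG_{\kb},\Z/\ell)\to H^*(BG(\kb),\Z/\ell)$ is an isomorphism,
and there is an equivalence $BG(\kb)^\wedge_\ell\simeq(BG_\CC)^\wedge_\ell$.
\item The canonical map $BG(k)^\wedge_\ell\to\bigl(BG(\kb)^\wedge_\ell\bigr)^{h\phi}$ is an equivalence.
\end{enumerate}
\end{thm}
\begin{proof}
For (1) see \cite[\S\S1--2]{FM84}.
Given (1), statement (2) is the Lang square of \cite[Theorem 12.2]{Fri82}; cf.\ \cite[Theorem 3.1]{BMO12}.
\end{proof}

The following argument is Quillen's \cite[\S11]{Qui72}. We include it in order to cover non-split groups.

\begin{lem}\label{lem:quillen}
If $K/k$ is an infinite algebraic extension, then $\tilde H_*(G(K),\F_p)=0$.
\end{lem}
\begin{proof}
Fix $i>0$. It is enough to see that $H_i(G(L),\F_p)=0$ for extensions $L/k$ with $p^s$ elements and $s$ large.
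Let $L^\times$ act on $U(L)$ through the sum of the positive coroots.
As $U(L)$ is a Sylow $p$-subgroup, $H_i(G(L),\F_p)$ is a quotient of the coinvariants of $H_i(U(L),\F_p)$.
Filter $U$ by the height $j$ of roots, and let $h$ be the largest height.
This is a central filtration whose quotients give $L$-vector spaces on which $t$ acts by $t^{2j}$.
By the Hochschild--Serre spectral sequence, each character of $L^\times$ in $H_i(U(L),\overline{\F}_p)$
is a nonempty product of at most $i$ characters $t\mapsto t^{2jp^a}$.
So it is $t\mapsto t^e$, where $e$ is a nonempty sum of at most $2hi$ powers of $p$.
A positive multiple of $p^s-1$ is never a sum of fewer than $s(p-1)$ powers of $p$.
Thus the coinvariants vanish once $s(p-1)>2hi$.
\end{proof}

\section{Effectivity of classifying spaces}\label{sec:effective}

In this section we show that Theorems~\ref{thm:tower} and~\ref{thm:rigidity} apply to $\Bmot G$, for $G$ as in Section~\ref{sec:groups}.
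Statements of this kind for split groups appear in \cite{Mor11,ABH23}.
Our proof compares $G$ with the affine space $V$.

\begin{prop}\label{prop:G-effective}
The spectrum $\Sus G\in\SHs(k)$ is $2$-effective.
\end{prop}
\begin{proof}
Call a map of $S^1$-spectra \emph{negligible} if its cofiber is $2$-effective. Such maps satisfy two-out-of-three.
We must show that $\Susp G\to\one$ is negligible.
The maps $\Susp G_1\to\Susp G$ and $\Susp V_1\to\Susp V\simeq\one$ are negligible by Lemma~\ref{lem:purity}(1).
It thus suffices to show that $\Susp\theta$ is negligible.

Put $D=G_1\setminus G_0$ and $D'=V_1\setminus T$.
The divisor $D'$ is cut out by the norm $V\to\A^1$, and by Lemma~\ref{lem:bruhat}(2) its pullback cuts out $D$.
Homotopy purity gives a map of cofiber sequences
\[
\begin{tikzcd}
\Susp G_0\ar[r]\ar[d]&\Susp G_1\ar[r]\ar[d,"\theta"]&\Susp D\wedge\Pp^1\ar[d]\\
\Susp T\ar[r]&\Susp V_1\ar[r]&\Susp D'\wedge\Pp^1 .
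\end{tikzcd}
\]
The left vertical map is an equivalence, as $G_0\cong U^-\times T\times U$.
Both $D$ and $D'$ have $\Spec A$ as their scheme of connected components, and $D\to D'$ is a map over $\Spec A$.
Each component of $D'$ is open in an affine space over the corresponding factor $L$ of $A$.
By Lemma~\ref{lem:bruhat}(1) the same is true for $D$.
So $\Susp D\to\Susp D'$ has $1$-effective cofiber by Lemma~\ref{lem:purity}(2).
Hence the right vertical map is negligible, and so is the middle one.
\end{proof}

\begin{thm}\label{thm:effective}
The motivic space $\Bmot G$ is simply connected and $2$-effective. So is $\Bmot G_{\kb}$ over $\kb$.
\end{thm}
\begin{proof}
The bar construction filters $\Sus\Bmot G$ with quotients $\Sigma^n(\Sus G)^{\wedge n}$, $n\ge1$.
These are $2$-effective by Proposition~\ref{prop:G-effective}, and remain so after base change to $\kb$.
Now apply Proposition~\ref{prop:sections} and Lemma~\ref{lem:criterion}.
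\end{proof}

\section{Homotopy groups at the characteristic}\label{sec:at-p}

From now on $k=\F_q$. In this section we prove the first half of Theorem~\ref{intro:descent}.
The argument resembles the one by which Hiller and Kratzer showed that
the higher K-groups of a perfect field are uniquely $p$-divisible \cite{Hil81,Kra80}.

The $q$-power Frobenius maps $\Fr_Y\colon Y\to Y$ form an endomorphism of the identity functor of $\Sm_k$.
For a presheaf $N$ of anima or spectra, let $\Fr_N\colon N\to N$ be given on $N(Y)$ by pullback along $\Fr_Y$.
This is natural in $N$, and recovers $\Fr_Y$ on representable presheaves.
It is compatible with suspension spectra and, by naturality, with motivic localization.
Since $\Fr_{\Spec k}$ is the identity,
\begin{equation}\label{eq:identity}
 \Fr_N\text{ induces the identity of }N(k).
\end{equation}

\begin{lem}\label{lem:frobenius}
Let $Y\in\Sm_k$ and $N=\Susp Y\wedge\Gm^{\wedge w}\in\SHs(k)$. Then
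\[
 \Fr_N^2=q^{2w}\cdot(\Fr_Y^2\wedge\mathrm{id}).
\]
\end{lem}
\begin{proof}
The map $\Fr_N$ is the smash product of $\Fr_Y$ with $w$ copies of $t\mapsto t^q$.
The class of the latter in $\mathrm{GW}(k)$ is $q+x$ with $x$ of rank zero.
As $k$ is finite, $2x=x^2=0$. Therefore $(q+x)^2=q^2$.
\end{proof}

\begin{lem}\label{lem:stable-at-p}
Let $E\in\SH(k)$ be $1$-effective and $K/k$ algebraic. Then $p$ acts invertibly on $E(K)$.
\end{lem}
\begin{proof}
We may assume that $K$ is finite.
By Theorem~\ref{thm:levine}(1) it suffices to show that $p$ acts invertibly on $N(K)$ for all $1$-effective $N\in\SHs(k)$.
Evaluation preserves colimits, so let $N=\Susp Y\wedge\Gm$. After base change we may also assume that $K=k$.
By \eqref{eq:identity} and Lemma~\ref{lem:frobenius}, the identity of $\pi_*N(k)$ is $q^2$ times an endomorphism.
\end{proof}

\begin{prop}\label{prop:at-p}
Let $X$ be simply connected and $2$-effective, and let $K/k$ be algebraic.
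The homotopy groups of $X(K)$ are $\Z[\frac1p]$-modules.
\end{prop}
\begin{proof}
Take the tower of Theorem~\ref{thm:tower}.
By Lemma~\ref{lem:stable-at-p}, the five lemma and induction on $i$, the prime $p$ acts invertibly on $\pi_nX_i(K)$ for all $n\ge2$.
For large $i$ this group is $\pi_nX(K)$.
\end{proof}

\section{Rational homotopy groups}\label{sec:rational}

In this section we show that $B\Sing G(K)$ is rationally trivial, by a weight argument in the style of Soul\'e \cite{Sou84}.
Here effectivity is not enough for our proof, and we use all the Bruhat cells.
Let $\mathcal T(w)\subset\SHs(k)$ be the thick subcategory generated by the spectra
$\Susp\Spec L\wedge\Gm^{\wedge v}$ with $L/k$ finite and $v\ge w$.

\begin{lem}\label{lem:tate-torsion}
If $N\in\mathcal T(1)$, then the groups $\pi_*N(k)$ are torsion.
\end{lem}
\begin{proof}
It suffices to treat $N=\Susp\Spec L\wedge\Gm^{\wedge v}$ with $v\ge1$. Put $m=[L:k]$.
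Lemma~\ref{lem:frobenius} gives $\Fr_N^{2m}=q^{2mv}$.
By \eqref{eq:identity}, the nonzero integer $q^{2mv}-1$ annihilates $\pi_*N(k)$.
\end{proof}

\begin{lem}\label{lem:G-tate}
For $G$ simply connected and semisimple, $\Sus G\in\mathcal T(1)$.
\end{lem}
\begin{proof}
Let $L/k$ be finite, $A'$ a finite \'etale $L$-algebra, and $S=\Res_{A'/L}\Gm$.
We claim that the cofiber of $\Susp S\to\Susp\Spec L$ lies in $\mathcal T(1)$, so that $\Susp S\in\mathcal T(0)$.
Stratify the affine space $\Res_{A'/L}\A^1$ by the Galois orbit of the set of vanishing coordinates.
The open stratum is $S$. Every other stratum is a torus of the same kind over a finite extension of $L$,
has smaller dimension, and has trivial normal bundle.
The claim follows from homotopy purity by induction on $\dim S$.

In particular, the cofiber of $\Susp G_0\simeq\Susp T\to\one$ is in $\mathcal T(1)$.
By the claim, Lemma~\ref{lem:bruhat}(1) and purity, so is the cofiber of $\Susp G_0\to\Susp G$.
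Hence so is the fiber $\Sus G$ of $\Susp G\to\one$.
\end{proof}

\begin{lem}\label{lem:hurewicz}
Let $X$ be a pointed simply connected motivic space.
The stabilization map $\pi_n(\Omega X)\otimes\Q\to\pi_n(\Sus\Omega X)\otimes\Q$ is injective for $n\ge1$,
where $\Sus\Omega X$ is formed in $\SHs(k)$.
\end{lem}
\begin{proof}
Quillen \cite[Part I, \S3]{Qui69} assigns to a pointed simply connected anima $Y$ a simplicial $\Q$-vector space $\lambda(Y)$,
the primitives in the completed group algebra of its Kan loop group.
The logarithm is a natural pointed map $\Omega Y\to\lambda(Y)$,
and it induces isomorphisms $\pi_n(\Omega Y)\otimes\Q\cong\pi_n\lambda(Y)$.

Apply this to the sectionwise simply connected cover of $X$, whose sheafification is $X$.
After sheafifying, we obtain a Nisnevich sheaf of connective spectra $\Lambda$ and a pointed map $\Omega X\to\Omega^\infty\Lambda$
that identifies $\pi_n\Lambda$ with $\pi_n(\Omega X)\otimes\Q$.
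These sheaves are strictly $\A^1$-invariant, so $\Lambda\in\SHs(k)$.
By adjunction the map factors through $\Omega^\infty\Sus\Omega X$, which proves the lemma.
\end{proof}

\begin{thm}\label{thm:torsion}
Let $G$ be simply connected and semisimple over $k$, and let $K/k$ be algebraic.
The homotopy groups of $(\Bmot G)(K)$ are torsion, and have no $p$-torsion.
\end{thm}
\begin{proof}
By passing to a colimit and changing the base field, we may assume that $K=k$.
By Proposition~\ref{prop:sections} and Lemma~\ref{lem:hurewicz},
the group $\pi_{n+1}((\Bmot G)(k))\otimes\Q$ embeds into $\pi_n((\Sus G)(k))\otimes\Q$.
The latter vanishes by Lemmas~\ref{lem:tate-torsion} and~\ref{lem:G-tate}.
There is no $p$-torsion by Theorem~\ref{thm:effective} and Proposition~\ref{prop:at-p}.
\end{proof}

\section{Galois descent}\label{sec:descent}

In this section we prove the second half of Theorem~\ref{intro:descent}.
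We treat motives first, then spectra, and then spaces. For $E\in\SH(k)$ put
\[
 \delta(E)=\fib\bigl(E(k)\to E(\kb)^{h\phi}\bigr).
\]
Since $(-)^{h\phi}$ is a finite limit, $\delta$ is exact and preserves colimits.

\begin{lem}\label{lem:motives}
If $E\in\SH(k)$ is $1$-effective, then $\delta(H\Z/\ell\wedge E)=0$.
\end{lem}
\begin{proof}
We may assume that $E=\Susp Y\wedge\Gm$ with $Y\in\Sm_k$.
Modules over $H\Z[\frac1p]$ are Voevodsky motives with $\Z[\frac1p]$-coefficients \cite{HKO17},
and there the motive of $Y$ lies in the thick subcategory generated by motives of smooth projective varieties \cite{Bon11}.
So we may assume that $Y$ is smooth and projective of pure dimension $d$.
Poincar\'e duality gives, naturally in the finite extension $K/k$,
\[
 (H\Z/\ell\wedge E)(K)\simeq R\Gamma\bigl(Y_K,\Z/\ell(d+1)\bigr)[2d+1].
\]

We claim that motivic and \'etale cohomology of $Y_K$ agree in weight $d+1$.
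Compare the two coniveau spectral sequences.
A point of $Y_K$ with closure of dimension $j$ and residue field $F$ contributes the maps
\[
 H^i\bigl(F,\Z/\ell(j+1)\bigr)\to H^i_\et\bigl(F,\mu_\ell^{\otimes(j+1)}\bigr).
\]
For $i\le j+1$ these are isomorphisms by the norm residue theorem \cite{Voe11}.
For $i>j+1$ both groups vanish, the second because $F$ has cohomological dimension at most $j+1$.
This proves the claim. Passing to the colimit, it also holds for $K=\kb$.

It remains to observe that
\[
 R\Gamma_\et\bigl(Y,\mu_\ell^{\otimes(d+1)}\bigr)\simeq R\Gamma_\et\bigl(Y_{\kb},\mu_\ell^{\otimes(d+1)}\bigr)^{h\phi}.
\]
This is the Hochschild--Serre spectral sequence, as $\hat\Z$ and $\Z$ have the same cohomology with discrete torsion coefficients.
\end{proof}

\begin{prop}\label{prop:stable-descent}
If $E\in\SH(k)$ is $1$-effective, then the homotopy groups of $\delta(E)$ are $\Q$-vector spaces.
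\end{prop}
\begin{proof}
By Lemma~\ref{lem:stable-at-p} we have $\delta(E)/p=0$.
To show that $\delta(E)/\ell=0$, we may assume that $E=\Susp Y\wedge\Gm$, which is compact.

Put $J=f_1\one$. By Theorem~\ref{thm:levine}(2), the cofiber of $J^{\wedge(w+1)}\wedge E\to J^{\wedge w}\wedge E$
is $H\Z\wedge J^{\wedge w}\wedge E$.
Lemma~\ref{lem:motives} and induction on $w$ show that
\[
 \delta(J^{\wedge w}\wedge E)/\ell\to\delta(E)/\ell
\]
is an equivalence for every $w$.
It factors through $\delta(f_wE)/\ell$, because $J^{\wedge w}\wedge E$ is $w$-effective.
Hence $\pi_n(\delta(f_wE)/\ell)\to\pi_n(\delta(E)/\ell)$ is surjective for all $n$ and $w$.

The functors $f_w$ commute with base change to $\kb$ \cite[\S4]{Hoy15}.
Applying Theorem~\ref{thm:levine}(3) over $k$ and over $\kb$, we see that the homotopy groups
of $(f_wE)(k)/\ell$ and of $(f_wE)(\kb)/\ell$ form pro-zero towers.
Pro-zero towers are closed under subquotients and extensions, so $(\pi_n(\delta(f_wE)/\ell))_w$ is pro-zero as well.
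The above surjection is therefore zero for large $w$.
\end{proof}

\begin{thm}\label{thm:descent}
Let $X$ be a simply connected $2$-effective motivic space over $k$.
Suppose that $X(K)$ has torsion homotopy groups for all finite $K/k$.
Then $X(k)\to X(\kb)^{h\phi}$ is an isomorphism on $\pi_n$ for $n\ge2$.
If also $\pi_2X(\kb)=0$, it is an equivalence.
\end{thm}
\begin{proof}
For a pointed motivic space $Y$, let $\Phi(Y)$ be the fiber of $Y(k)\to Y(\kb)^{h\phi}$ over the base point.
The functor $\Phi$ preserves finite limits. So the tower of Theorem~\ref{thm:tower} gives fiber sequences
\[
 \Phi(X_{i+1})\to\Phi(X_i)\to\Omega^\infty\delta(E_i).
\]
By Proposition~\ref{prop:stable-descent}, the five lemma and induction on $i$,
the group $\pi_n\Phi(X_i)$ is a $\Q$-vector space for $n\ge2$.
Consequently $\pi_1\Phi(X_{i+1})$ is an extension of a subgroup of $\pi_1\Phi(X_i)$
by the $\Q$-vector space $\operatorname{coker}(\pi_2\Phi(X_i)\to\pi_2\delta(E_i))$.
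By induction it is torsion-free.
Since $\pi_n\Phi(X)=\pi_n\Phi(X_i)$ for large $i$, the groups $\pi_n\Phi(X)$ are torsion-free for all $n\ge1$.

On the other hand, the homotopy groups of $X(k)$ and $X(\kb)$ are torsion.
The long exact sequences show that the same holds for $X(\kb)^{h\phi}$, and then for $\Phi(X)$.
Thus $\pi_n\Phi(X)$ is trivial for $n\ge1$, which gives the first claim.
If $\pi_2X(\kb)=0$, then $X(\kb)^{h\phi}$ is simply connected, as is $X(k)$. This gives the second.
\end{proof}

\section{Proof of weak homotopy invariance}\label{sec:main}

In this section we prove Theorem~\ref{intro:main}.
Until Theorem~\ref{thm:main}, the group $G$ is simply connected and semisimple over $k=\F_q$.
We write $X=\Bmot G$, so that $X(K)=B\Sing G(K)$.

\begin{lem}\label{lem:closed}
The map $c_{\kb}\colon BG(\kb)\to X(\kb)$ is an isomorphism on mod $\ell$ homology, and $X(\kb)$ is $2$-connected.
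\end{lem}
\begin{proof}
Work over $\kb$, and consider the commutative square
\[
\begin{tikzcd}
H^*_\et(\Bmot G_{\kb},\Z/\ell)\ar[r,"\cong"]\ar[d,"\varepsilon"']&H^*_\et(BG_{\kb},\Z/\ell)\ar[d,"\varepsilon"]\\
H^*(B\Sing G(\kb),\Z/\ell)\ar[r,"c_{\kb}^*"]&H^*(BG(\kb),\Z/\ell).
\end{tikzcd}
\]
The left map is an isomorphism by Theorems~\ref{thm:effective} and~\ref{thm:rigidity},
and the right one by Theorem~\ref{thm:friedlander}(1). This proves the first claim.

Since $BG_\CC$ is $3$-connected, it follows that $H^2(X(\kb),\Z/\ell)=H^3(X(\kb),\Z/\ell)=0$.
By the universal coefficient theorem, $\pi_2X(\kb)=H_2(X(\kb),\Z)$ is uniquely $\ell$-divisible for every $\ell\neq p$.
By Theorem~\ref{thm:torsion} it is zero.
\end{proof}

\begin{rmk}\label{rmk:FM}
The left vertical map in this square is an isomorphism over every algebraically closed extension of $k$.
Over such a field, weak homotopy invariance with $\Z/\ell$-coefficients is therefore equivalent to the
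Friedlander--Milnor conjecture, which asserts that the right vertical map is an isomorphism.
This reduction is the one put forward by Morel \cite{Mor11}.
\end{rmk}

\begin{prop}\label{prop:finite}
The map $c_k\colon BG(k)\to X(k)$ is an isomorphism on homology with $\Z[\frac1p]$-coefficients.
\end{prop}
\begin{proof}
Both sides are rationally acyclic, since $G(k)$ is finite and by Theorem~\ref{thm:torsion}.
It remains to treat $\Z/\ell$-coefficients.
By \cite[I.5.5]{BK72} it suffices to show that the top map in the commutative square
\[
\begin{tikzcd}
BG(k)^\wedge_\ell\ar[r]\ar[d]&X(k)^\wedge_\ell\ar[d]\\
\bigl(BG(\kb)^\wedge_\ell\bigr)^{h\phi}\ar[r]&\bigl(X(\kb)^\wedge_\ell\bigr)^{h\phi}
\end{tikzcd}
\]
is an equivalence.
The left map is an equivalence by Theorem~\ref{thm:friedlander}(2), and the bottom map by Lemma~\ref{lem:closed}.

Theorems~\ref{thm:effective} and~\ref{thm:torsion} and Lemma~\ref{lem:closed} verify the hypotheses of Theorem~\ref{thm:descent}.
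Hence $X(k)\simeq X(\kb)^{h\phi}$, and there is a fiber sequence
\[
 \Omega X(\kb)\to X(k)\to X(\kb)
\]
of simply connected anima. By the fiber lemma \cite[II.4.8]{BK72}, $\ell$-completion preserves this sequence
and the path fibration of $X(\kb)$. So the right map of the square is an equivalence, and therefore so is the top one.
\end{proof}

\begin{thm}[Weak homotopy invariance]\label{thm:main}
Let $K$ be an algebraic extension of $\F_p$ and $G$ a connected reductive group over $K$.
The fiber of $c_K\colon BG(K)\to B\Sing G(K)$ is $\Z[\frac1p]$-acyclic. If $K$ is infinite, it is acyclic.
\end{thm}
\begin{proof}
\textbf{Step 1:} \emph{Reduction to simply connected groups.}
The fiber of $c_K$ is the simplicial set $G(\Delta_K^\bullet)/G(K)$.
Let $\tilde G\to G$ be the simply connected cover of the derived group, with kernel $\mu$. We claim that
\[
 \tilde G(\Delta^n_K)/\tilde G(K)\to G(\Delta^n_K)/G(K)
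\]
is bijective. Fix a vertex $v$ of $\Delta^n_K$. Every coset has a unique representative $g$ with $g(v)=1$,
so we have to show that such a $g\colon\Delta_K^n\to G$ has a unique lift $\tilde g$ with $\tilde g(v)=1$.
By Galois descent we may check this over $\bar K$.
The morphism $g$ lands in the derived group, since maps from an affine space to a torus are constant.
The pullback of $\tilde G$ is then an fppf $\mu$-torsor on $\Delta^n_{\bar K}$.
As $\mu$ is a product of groups $\mu_m$, the Kummer sequence shows that this torsor is trivial,
and that $\mu(\Delta^n_{\bar K})=\mu(\bar K)$. This proves the claim.
So we may assume that $G$ is simply connected and semisimple.

\textbf{Step 2:} \emph{Homology.}
The group $G$ is defined over a finite subfield $k$ of $K$,
and $c_K$ is the filtered colimit of the $c_L$ for finite fields $k\subset L\subset K$.
By Proposition~\ref{prop:finite}, $c_K$ is an isomorphism on $\Z[\frac1p]$-homology.
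Its target is simply connected and, by Theorem~\ref{thm:torsion}, has the mod $p$ homology of a point.
If $K$ is infinite, then by Lemma~\ref{lem:quillen} so does its source.
In that case $c_K$ is an isomorphism on integral homology.

\textbf{Step 3:} \emph{The fiber.}
Let $R=\Z$ if $K$ is infinite, and $R=\Z[\frac1p]$ otherwise.
The target of $c_K$ is simply connected. By the Serre spectral sequence, the lowest nonzero reduced $R$-homology group
of the fiber would be a nonzero relative $R$-homology group of $c_K$. By Step 2 there is none.
\end{proof}

\section{Application: Motivic homotopy groups over finite fields}\label{sec:application}

In this section we read off the homotopy type of $\Sing G(\F_q)$.
By Theorem~\ref{thm:friedlander}(1), the Frobenius induces a self-equivalence of $(BG_\CC)^\wedge_\ell$,
and hence one of its loop space $(G_\CC)^\wedge_\ell$. We denote both by $\phi$.

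\begin{cor}\label{cor:groups}
Let $G$ be simply connected and semisimple over $k=\F_q$.
\begin{enumerate}
\item The anima $B\Sing G(k)$ is the localization of $BG(k)$ at $\Z[\frac1p]$-homology.
If $G(k)$ is perfect, it is $BG(k)^+[\frac1p]$.
\item The groups $\pi_n^{\A^1}(G)(k)$ are finite of order prime to $p$.
\item There is an equivalence $(\Sing G(k))^\wedge_\ell\simeq((G_\CC)^\wedge_\ell)^{h\phi}$.
Writing $P_n=\pi_n(G_\CC)\otimes\Z_\ell$, we have exact sequences
\[
 P_{n+1}\xrightarrow{1-\phi}P_{n+1}\to\pi_n^{\A^1}(G)(k)\otimes\Z_\ell\to P_n\xrightarrow{1-\phi}P_n .
\]
\end{enumerate}
\end{cor}
\begin{proof}
The anima $B\Sing G(k)$ is simply connected, and its homotopy groups are $\Z[\frac1p]$-modules.
It is therefore local, and (1) follows from Proposition~\ref{prop:finite}.
Its reduced integral homology groups are those of $G(k)$ with $p$ inverted.
They are finite of order prime to $p$, so Serre's theory of classes gives (2).
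For (3), take loops in the square from the proof of Proposition~\ref{prop:finite}.
\end{proof}

For $\SL_2$ the right-hand side of (3) is a familiar space,
which also occurs in the study of loop spaces of completed classifying spaces of finite groups \cite{Levi95}.

\begin{cor}\label{cor:sl2}
There is an equivalence $\Sing\SL_2(\F_q)\simeq S^3\{q^2-1\}$. For $n\ge2$ there are exact sequences
\[
 0\to\pi_{n+1}(S^3)/(q^2-1)\to\pi_n^{\A^1}(\Pp^1)(\F_q)\to\pi_n(S^3)[q^2-1]\to0 .
\]
\end{cor}
\begin{proof}
The Frobenius acts on the diagonal torus by $t\mapsto t^q$, and hence multiplies the second Chern class by $q^2$.
So $\phi$ is a self-map of $(S^3)^\wedge_\ell$ of degree $q^2$, and is homotopic to the $q^2$-th power map of this group.
The equalizer of that map and the identity is the fiber of the $(q^2-1)$-th power map.
By Corollary~\ref{cor:groups}(3), the two anima in the statement have equivalent $\ell$-completions for all $\ell\ne p$.
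Both are connected and simple, with finite homotopy groups of order prime to $p$.
Each is thus the product of these completions, which proves the first claim.

For $n\ge2$, the maps $\SL_2\to\A^2\setminus0\to\Pp^1$ are isomorphisms on $\pi_n^{\A^1}$ \cite{Mor12}.
The $m$-th power map of $S^3$ induces multiplication by $m$ on homotopy groups.
The second claim is therefore the long exact sequence of $S^3\{q^2-1\}\to S^3\to S^3$.
\end{proof}

\end{document}
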